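# Positive scalar curvature on manifolds with torsion-free fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold of dimension $n\ge5$ with an arbitrary torsion-free fundamental group $\Gamma$. If $M$ is spin, we prove that it admits a metric of positive scalar curvature if and only if its fundamental class vanishes in the connective real K-homology $ko_n(B\Gamma)$. If $M$ is oriented and its universal cover is not spin, the same holds with $H_n(B\Gamma;\mathbb Z)$. No stabilization, multiple or Novikov-type hypothesis is needed.

## 1. Introduction

We write psc for positive scalar curvature. Stolz's exact sequence
$$\cdots\to \mathrm{Pos}^{\rm spin}_n(B\Gamma)\to\Omega^{\rm spin}_n(B\Gamma)\to R^{\rm spin}_n(B\Gamma)\to\cdots$$
organizes the existence and classification problems for psc metrics. Piazza and Schick [PS] mapped it to the Higson–Roe sequence. Zenobi [Z] identified the latter, with its $\varrho$-classes, with the sequence of the adiabatic groupoid. The basic question behind this theory is which closed manifolds carry psc. The analytic sequences are Bott periodic, and periodic invariants cannot answer it [Sc, DSS]. We give an answer for torsion-free groups.

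**Theorem A.** *Let $M$ be a closed connected manifold of dimension $n\ge5$ with torsion-free fundamental group $\Gamma$, and let $u:M\to B\Gamma$ classify its universal cover.*

1. *If $M$ is spin, then $M$ admits psc if and only if $u_*[M]=0$ in $ko_n(B\Gamma)$.*
2. *If $M$ is oriented and its universal cover is not spin, then $M$ admits psc if and only if $u_*[M]=0$ in $H_n(B\Gamma;\mathbb Z)$.*

The new part is the following obstruction, which holds for all groups.

**Theorem B.** *Let $\Gamma$ be a discrete group. Let $\Lambda\subset\mathbb Q$ be the ring obtained from $\mathbb Z$ by inverting the orders of the torsion elements of $\Gamma$. Let $M$ be a closed connected psc manifold of dimension $n\ge2$, and $u:M\to B\Gamma$ any map.*

1. *If $M$ is spin, then $u_*[M]=0$ in $ko_n(B\Gamma)\otimes\Lambda$.*
2. *The map $u^*:H^j(B\Gamma;A)\to H^j(M;A)$ is zero for all $j\ge n-1$ and all $\Lambda\Gamma$-modules $A$.*

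Lens spaces show that the torsion orders must be inverted.

*Proof of Theorem A from Theorem B.* Here $\Lambda=\mathbb Z$, so Theorem B gives necessity. In case 2 one takes $A=\mathbb Q/\mathbb Z$. Sufficiency is the theorem of Stolz and Jung, with part of the proof due to Führing ([RS, Theorem 4.11], [F], [St2, Theorem 1.7]). It says that in cases 1 and 2, for any fundamental group, $M$ admits psc if its class in $ko_n(B\Gamma)$, respectively $H_n(B\Gamma;\mathbb Z)$, is represented by some psc manifold. The zero class is so represented. ∎

**Corollary C.**

1. *For $M$ as in either case of Theorem A, $M\times T^k$ admits psc if and only if $M$ does. So Rosenberg's $S^1$-stability conjecture holds for these manifolds.*
2. *In case 2, $M$ admits psc whenever it receives a degree-one map from a closed psc manifold. In particular, psc is homotopy invariant in this class.*
3. *For $\Gamma$ finitely presented and torsion-free and $n\ge5$, the sequence $\mathrm{Pos}^{\rm spin}_n(B\Gamma)\to\Omega^{\rm spin}_n(B\Gamma)\to ko_n(B\Gamma)$ is exact.*

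*Proof.* For 1, the product with $[T^k]$ is split injective. For 2, apply Theorem B to the source. For 3, surgery represents each bordism class by a connected manifold with fundamental group $\Gamma$. ∎

Theorem A does not cover dimension four, non-orientable manifolds, or non-spin manifolds with spin universal cover.

### Previous results

For trivial $\Gamma$, Theorem A is due to Gromov–Lawson [GL1] and Stolz [St1]. For general $\Gamma$, the strongest results I know are from 2026.

- OpenAI [O1] proved that psc implies $u_*[M]=0$ in $H_n(B\Gamma;\mathbb Q)$.
- OpenAI [O2] proved that the universal cover of a closed psc manifold maps to an $(n-2)$-complex with uniformly bounded fibres. That statement includes neither equivariance nor a gradient bound.
- Ma, Wang, Xie, Yu and Zhu [MWXYZ] proved that the Dirac class of a spin psc manifold vanishes in the *periodic* group $KO_n^\Gamma(\underline E\Gamma)$. They deduced criteria for psc after taking a multiple of the bordism class, or after multiplying by Bott manifolds.

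These results do not decide whether $M$ itself has psc. Vanishing in $KO_n(B\Gamma)$ is not sufficient, even for torsion-free $\Gamma$ [DSS]. The examples showing this use the Schoen–Yau–Schick obstruction, which needs many classes in $H^1$ (see [J] for all dimensions). Theorem B shows that, for torsion-free $\Gamma$, *every* nonzero class in the kernel of $ko_n(B\Gamma)\to KO_n(B\Gamma)$ obstructs psc. So does every nonzero torsion class in $H_n(B\Gamma;\mathbb Z)$.

### Method

The map $ko_n(X)\to KO_n(X)$ is injective if $\dim X\le n+1$. So a Dirac argument proves connective vanishing if it can be run inside the $(n+1)$-skeleton of $B\Gamma$. This requires a map into that skeleton whose gradient is small compared with the scalar curvature. Cellular approximation destroys such bounds.

The main new tool, Theorem 3.1, pushes a map off any cell of dimension at least $n-1$ and keeps the bound, by changing the metric. Equivariance comes from two spaces of colourings of $\Gamma$, whose averaging maps have denominators $2$ and $3$ respectively.

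The graph deformation of §2 and the telescoping estimate of Lemma 4.1 are the method of [O1]; see also [MWXYZ]. We need a compactly supported version with a path of metrics, and prove it in full. The induction in §3 builds on Schoen–Yau descent [SY] and Gromov's $\mu$-bubbles [G]. Its treatment of singular sets is in the spirit of the blow-up arguments of [BW, BZ]. The parameter manifold in §5 comes from [GL2, CGM, MWXYZ]. None of the 2026 results is used as an input.

## 2. Stretching a metric along a wall

In §§2–3, manifolds have no boundary but may be disconnected, noncompact and incomplete.

### 2.1. Weighted scalar curvature

Let $R_g$ be the scalar curvature, and put
$$Q_g(\varphi)=\int(4|d\varphi|^2+R_g\varphi^2)\,d\mathrm{vol}_g .$$
Write $g\succeq V$ if $Q_g(\varphi)\ge\int V\varphi^2d\mathrm{vol}_g$ for all $\varphi\in C_c^\infty$.

For a measure $\mu=e^\psi\mathrm{vol}_g$ put $S(g,\mu)=R_g-2\Delta\psi-|d\psi|^2$. Integration by parts gives
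$$Q_g(\varphi)=\int\big(4|d\varphi-\tfrac12\varphi\,d\psi|^2+S(g,\mu)\varphi^2\big)\,d\mathrm{vol}_g.\tag{2.1}$$
Thus $g\succeq S(g,\mu)$.

Conversely, suppose $g\succeq V$ with $V$ smooth. Then there is $w>0$ with $-4\Delta w+R_gw\ge Vw$. On compact components take a first eigenfunction. On the others use an exhaustion and the Harnack inequality, as in [FS]. The measure $\mu=w^2\mathrm{vol}_g$ has $S\ge V$. Hence if $V$ is continuous and positive, some $\mu$ has $S(g,\mu)\ge\frac34V$.

We also need a gluing formula. Let $\vartheta:M\to[0,1]$ be smooth and supported in an open set $U$. Suppose $g'=g$ on $\{\vartheta<1\}$, that $g\succeq V$ on $M$, and that $g'\succeq V'$ on $U$. Adding the inequalities for $\varphi\cos\frac{\pi\vartheta}2$ and $\varphi\sin\frac{\pi\vartheta}2$ gives
$$g'\succeq V\cos^2\tfrac{\pi\vartheta}2+V'\sin^2\tfrac{\pi\vartheta}2-\pi^2|d\vartheta|_g^2.\tag{2.2}$$

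### 2.2. The deformation

A *profile* is a smooth even function $W:\mathbb R\to[1,\infty)$ with
$$W(0)=1,\qquad W''(0)>0,\qquad 0<sW'/W\le1\ \ (s>0),\qquad \sup s/W<\infty .$$
Put $a=\sqrt{1-W^{-2}}$ for $s\ge 0$. It extends to a smooth odd function with $a'>0$ and $a'=O(s^{-3})$ at infinity.

For a smooth function $v$ put $s=|dv|_g$ and $X=(a(s)/s)\nabla v$. Where $s>0$ we have $X=a\nu$ with $\nu=\nabla v/s$. For $\tau\in[0,1]$ define
$$g_\tau^{-1}=g^{-1}-\tau^2X\otimes X,\qquad\theta_\tau=\sqrt{1-\tau^2a^2}.$$
Then $g_\tau\ge g$ and $|dv|_{g_1}=s/W(s)$. The measure $\mu$ is kept fixed.

**Lemma 2.1.** *Let $H=\operatorname{div}_\mu X$. Where $s>0$,*
$$S(g_\tau,\mu)-S(g,\mu)\ge\tau^2\big(H^2+2X(H)+(\nu a)^2\big)+|d\log\theta_\tau|^2_{g_\tau}.$$

*Proof.* Write $\theta=\theta_1$. We use only that $\kappa=-s\theta'/\theta=saa'/(1-a^2)$ lies in $[0,1]$. This persists when $a$ is replaced by $\tau a$, so we may take $\tau=1$.

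Locally write $g=N^2dv^2+g_v$ with $N=1/s$, and $\mu=dv\,\mu_v$, where $g_v$ and $\mu_v$ live on the level sets. For a function $c$ put
$$E(c)=(\operatorname{div}_\mu c\nu)^2+2c\,\nu(\operatorname{div}_\mu c\nu).$$
The Gauss and Riccati equations give
$$R_g=R_{g_v}-2N^{-1}\Delta_{g_v}N-|\mathrm{II}|^2-(\operatorname{div}\nu)^2-2\nu(\operatorname{div}\nu).$$
Adding the terms in $\psi$ yields
$$S(g,\mu)=S(g_v,\mu_v)-|\nabla^\top\log N|^2-|\mathrm{II}|^2-E(1).$$

Passing to $g_1$ preserves $g_v$ and $\mu_v$. It replaces $N$, $\mathrm{II}$ and $E(1)$ by $N/\theta$, $\theta\,\mathrm{II}$ and $E(\theta)$. With $k=\operatorname{div}_\mu\nu$,
$$E(c)=c^2(k^2+2\nu k)+2k\,\nu(c^2)+\nu\nu(c^2)-(\nu c)^2 .$$
Since $a^2+\theta^2=1$, we get $E(1)-E(\theta)=E(a)+(\nu a)^2+(\nu\theta)^2$. Here $E(a)=H^2+2X(H)$.

Finally $\nabla^\top\log\theta=\kappa\nabla^\top\log N$, so
$$|\nabla^\top\log N|^2-|\nabla^\top\log(N/\theta)|^2=(2\kappa-\kappa^2)|\nabla^\top\log N|^2\ge|\nabla^\top\log\theta|^2 .$$
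The lemma follows because $|d\log\theta|_{g_1}^2=|\nabla^\top\log\theta|^2+(\nu\theta)^2$. ∎

Fix $0\le\alpha<1$ and $\eta>0$, and put $b=(a^2+\eta^2)^{\alpha/2}$. Note that $b\ge a$ and $b\ge\eta^\alpha$.

**Lemma 2.2.** *Let $A_0,A_1\subset M$ be closed sets with disjoint open neighbourhoods $U_0,U_1$, such that $M\setminus(A_0\cup A_1)$ is relatively compact. There is a constant $B$ with the following property.*

*Let $h$ be smooth on $M\times[0,1]$, with $\partial_vh>0$, $h\ge B$ over $U_0$, and $h\le-B$ over $U_1$. For every $\varepsilon>0$ there is a smooth $v:M\to[0,1]$, equal to $i$ on $A_i$, such that, writing $h$ for $h(x,v(x))$:*

**(a)** *$S(g_\tau,\mu)\ge S(g,\mu)+|d\log\theta_\tau|_{g_\tau}^2-\mathcal L-\varepsilon$ for all $\tau$, where*
$$\mathcal L=\big(-(1-\alpha^2)b^2h^2-2bX(h)\big)_+ .$$

**(b)** *$\operatorname{div}_\mu X=bh$ on $\{\varepsilon<v<1-\varepsilon\}$.*

**(c)** *For $\alpha=0$ and the profiles $W_L=\sqrt{1+L^2s^2}$, we have $\mathcal L\le(2|\nabla_xh|-h^2)_+$. In this case $B$ is independent of $L$, and for fixed $h$ there is a bound on $|dv|_g$ independent of $L$.*

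*Proof.* Choose compact smooth domains $D'\subset\operatorname{int}D$ with $\overline{M\setminus(A_0\cup A_1)}\subset\operatorname{int}D'$. Extend $g$ and $\mu$ from $D$ to its double $\widehat D$. Extend $h$ to a bounded smooth function on $\widehat D\times\mathbb R$ with $\partial_vh>0$.

Let $c$ be smooth and convex with $c(t)=t_+$ for $|t|\ge\varepsilon'$, where $\varepsilon'<1$ is small. For large $\lambda$ put
$$F(x,v)=h-c(h-\lambda v)+c(\lambda(v-1)-h).$$
Then $F<0$ for $v<0$ and $F>0$ for $v>1$. Also
$$dF=\varsigma\,dh+(1-\varsigma)\lambda\,dv,\qquad 0\le\varsigma\le1,$$
and $|F-h|\le\varepsilon'$ wherever $\varsigma>0$. We solve
$$\operatorname{div}_\mu X=b\,F(x,v)\quad\text{on }\widehat D.\tag{2.3}$$

*Existence.* The maximum principle gives $0\le v\le1$. We have $\nabla X=\mathfrak a\nabla^2v$, where $\mathfrak a$ is positive definite with eigenvalues $a'$ and $a/s$. Commuting derivatives gives
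$$\langle\nabla v,\nabla\operatorname{div}_\mu X\rangle=\operatorname{div}_\mu(\tfrac12\mathfrak a\nabla s^2)-\operatorname{tr}(\mathfrak a\nabla^2v\nabla^2v)-(\mathrm{Ric}-\nabla^2\psi)(X,\nabla v).$$
At a positive maximum of $s$ the right side is at most $Cs$, and $db=0$. Hence at that point
$$\partial_vF\cdot s\le|\nabla_xh|+C\eta^{-\alpha}.$$
This bounds $s$ independently of $\lambda$ and of the profile.

The equation is therefore uniformly elliptic. The $C^{1,\beta}$ and Schauder estimates [GT, Chapters 13 and 6] bound all derivatives. The same estimates hold for $tF+(1-t)v$ in place of $F$, for $t\in[0,1]$. After division by $b$, the linearization has negative zeroth-order coefficient, so it is invertible. The continuity method, starting from $v=0$ at $t=0$, solves (2.3).

*Curvature.* We have $H=bF$ and $a|\nu\log b|\le\alpha|\nu a|$. Therefore
$$H^2+2X(H)+(\nu a)^2\ge(1-\alpha^2)b^2F^2+2b\varsigma X(h)\ge-\mathcal L-C\varepsilon'.$$
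For small $\varepsilon'$, Lemma 2.1 gives (a) on the closure of $\{s>0\}$. Elsewhere $g_\tau=g$.

*Localization.* Choose cutoffs $\zeta_i$ supported in $U_i$ and equal to $1$ near $A_i$. Fix a compact neighbourhood $D_0\subset U_0\cap\operatorname{int}D$ of $D'\cap\operatorname{supp}\zeta_0$. On a ball of small fixed radius $r$ about $x_0\in D_0$, put
$$w=-\log\big(1-d(\cdot,x_0)^2/r^2\big).$$
In the radial variable, $w''\le C(1+w'^2)$. Since $a'=O(s^{-3})$, the field $X$ associated with $w$ has $\operatorname{div}_\mu X\le C_0$. Put $B=C_0\eta^{-\alpha}+2$. For the profile $W_L$ use $w/L$ instead; then $C_0$ does not depend on $L$.

At a maximum of $v-w$ we get $F\le B-2$, hence $\lambda v\le B-1$. So $\lambda v(x_0)\le B-1$, and on $D_0$ equation (2.3) reads $\operatorname{div}_\mu X=b\lambda v$.

View this as a linear equation for $v$. On coordinate cubes, compare $v$ with multiples of $\sum_i\cosh(c_0\sqrt\lambda\,x_i)$ for small $c_0$. This gives $v=O(e^{-c_1\sqrt\lambda})$ on compact subsets of $\operatorname{int}D_0$. The $C^{1,\beta}$ bound is uniform in $\lambda$, and interior Schauder estimates lose only powers of $\lambda$. So $v\to0$ in $C^3$ on $D'\cap\operatorname{supp}\zeta_0$ as $\lambda\to\infty$. Symmetrically, after enlarging $B$, $v\to1$ in $C^3$ on $D'\cap\operatorname{supp}\zeta_1$.

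Replace $v$ on $D'$ by $(1-\zeta_0-\zeta_1)v+\zeta_1$, and extend by $i$ on $A_i$. For large $\lambda$, (a), (b) and the gradient bound persist. The bound on $\mathcal L$ in (c) follows from $X(h)\ge-|\nabla_xh|$. ∎

For any $A,B>0$ there is a smooth odd function $J$ with
$$0<J'\le2(A+J^2/A),\qquad J(1)\ge B.\tag{2.4}$$
Indeed, $A\tan2t$ satisfies the equality and blows up before $t=1$.

## 3. Avoiding a point

**Theorem 3.1.** *For $n\ge2$ and $k\ge n-1$ there is $C=C(n,k)$ with the following property. Let $(M,g)$ have dimension $n$. Let $V$ be continuous, and let $\rho>0$ and $f:M\to\mathbb R^k$ be smooth. Suppose that $\{|f|\le4\}$ is compact and that, for some constant $K\ge C$,*
$$g\succeq V\ge K\rho^{-2},\qquad|d\rho|\le1,\qquad|df|\le1/\rho .$$
*Then there are a smooth path of metrics $g_\tau$, $\tau\in[0,1]$, with $g_0=g$, a smooth function $0<\rho'\le\rho$, and a smooth map $f':M\to\mathbb R^k$ such that:*

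1. *$g_\tau=g$ and $\rho'=\rho$ outside $\{|f|\le3\}$;*
2. *$g_\tau\ge g/C$ and $g_\tau\succeq V/C$;*
3. *$g_1\succeq K/(C\rho'^2)$, $\ |d\rho'|_{g_1}\le C$ and $|df'|_{g_1}\le C/\rho'$;*
4. *$f'=f$ on $\{|f|\ge2\}$, and $\frac12\le|f'|\le3$ on $\{|f|\le2\}$.*

*Proof.* We use induction on $n$. We stretch $M$ until it contains an almost cylindrical neck, apply the inductive hypothesis to the cross-section, and insert the result into the neck.

The letter $C$ denotes constants depending only on $n$ and $k$. The letter $C'$ denotes constants that may depend on the data, but not on the parameter $L$ below. Write $f=(f_1,\hat f)\in\mathbb R\times\mathbb R^{k-1}$.

**Step 1: stretching.** Choose a smooth $\beta:\mathbb R^k\to[0,1]$ supported in $\{|y|<3\}$, with $|d\beta|\le2$. On $\{|y|\le2\}$, require $\beta=1$ for $y_1\ge\frac12$ and $\beta=0$ for $y_1\le-\frac12$. Put $p=\beta\circ f$. Choose $\mu=e^\psi\mathrm{vol}_g$ with $S(g,\mu)\ge\frac34V$.

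Apply Lemma 2.2 on $\{|f|<4\}$ with $\alpha=0$, the profile $W_L$, and
$$A_i=\{p=i\},\qquad U_0=\{p<\tfrac15\},\qquad U_1=\{p>\tfrac45\},\qquad h=J(v+2-5p)/\rho.$$
Here $J$ satisfies (2.4) with $A=80$ and $J(1)$ large, independently of $L$. Then
$$2|\nabla_xh|-h^2\le(20J'+2|J|-J^2)\rho^{-2}\le3202\,\rho^{-2}.$$
For $K\ge10^5$ and small $\varepsilon$, the total loss is at most $V/4$.

We obtain uniformly Lipschitz functions $v_L$, extended by zero to $M$. We also obtain paths from $g$ to
$$g^L=g+L^2dv_L^2$$
through metrics that are $\ge g$ and $\succeq V/2$. Moreover $S(g^L,\mu)\ge V/2+|d\log\theta_1|^2_{g^L}$, and $\mu=\theta_1e^\psi\mathrm{vol}_{g^L}$. Using (2.1) and the inequality $4|x-\frac12y|^2+|y|^2\ge2|x|^2$, we get
$$Q_{g^L}(\varphi)\ge\int\big(\tfrac12V\varphi^2+2|d\varphi-\tfrac12\varphi\,d\psi|_{g^L}^2\big)\,d\mathrm{vol}_{g^L}.\tag{3.1}$$

**Step 2: the limiting cylinder.** Along a sequence $L\to\infty$, the $v_L$ converge uniformly to some $v_\infty$. Choose $v_*\in(\frac13,\frac23)$ such that $\{v_\infty=v_*\}$ has measure zero. Put
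$$t_L=L(v_L-v_*),\qquad O=\{\tfrac14<v_\infty<\tfrac34\}.$$
The graph of $t_L$ in $M\times\mathbb R$ is isometric to $(M,g^L)$, and $|dt_L|_{g^L}\le1$.

By Lemma 2.2(b), the weighted mean curvature of the graph over $O$ is $h(x,v_*+t/L)$. So its unit normal, extended by vertical translation, has divergence bounded by $C'$ on $O\times\mathbb R$. By the divergence theorem the subgraphs $E_L$ are uniformly almost minimizing there: a compactly supported change from $E_L$ to $E$ lowers the perimeter by at most $C'\,\mathrm{vol}(E\triangle E_L)$. Also $E_L\to\{v_\infty>v_*\}\times\mathbb R$ in $L^1_{\rm loc}$.

We use the classical compactness and regularity theory for such sets ([Ma, Chapters 21, 26, 28]; see [Mo] for Riemannian ambient spaces). The limit is almost minimizing, and the boundaries converge locally in Hausdorff distance. The limit boundary is regular off a closed set of codimension at least $8$ in the ambient space. Near a regular point, the boundaries are single graphs converging in $C^{1,\beta}$. By the mean curvature equation and Schauder estimates, our graphs then converge smoothly.

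So the limit boundary is $(\Sigma\sqcup Z)\times\mathbb R$. Here $\Sigma\cup Z\subset O$ is compact, $\Sigma$ is a smooth hypersurface, and $Z$ is compact of Hausdorff dimension at most $n-8$. In particular $Z=\emptyset$ if $n\le7$. Let $\bar g$ be the metric that $g$ induces on $\Sigma$. For fixed $T$ and large $L$ the following hold.

- **(N1)** The set $\{|t_L|\le5T\}$ lies in any prescribed neighbourhood of $\Sigma\cup Z$.
- **(N2)** For open $\Sigma'\Subset\Sigma$ there are open embeddings $\Phi_L:\Sigma'\times(-5T,5T)\to M$ with $t_L\Phi_L(y,t)=t$. Uniformly with all derivatives, $\Phi_L(y,t)\to y$ and $\Phi_L^*g^L\to\bar g+dt^2$.
- **(N3)** If $D\subset M$ is a fixed closed set with $D\cap(\Sigma\cup Z)\subset\Sigma'$, then the image of $\Phi_L$ contains $D\cap\{|t_L|<5T\}$.

**Step 3: extra positivity near $Z$.** If $Z=\emptyset$, put $G=1$ and $Y=0$. Otherwise $n\ge8$; put $q=(n-2)/(n-4)$. For $z\in Z$ let $r_z=d_g(\cdot,z)$. Let $G_z$ be $r_z^{4-n}$, cut off at a small fixed radius so that it is supported in $O$.

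To leading order, the Hessian of $r_z^{4-n}$ on $M\times\mathbb R$ has eigenvalues $(n-4)r_z^{2-n}$ times
$$n-3,\qquad-1\ \ (n-1\text{ times}),\qquad0 .$$
Its trace on any $n$-plane is thus at most $-(n-4)r_z^{2-n}$, to leading order. The graphs have bounded mean curvature over $O$. So the operator $\Delta_\psi=\Delta_{g^L}+\langle d\psi,d\,\cdot\rangle_{g^L}$ satisfies
$$\Delta_\psi G_z\le C'1_O-G_z^q$$
off $z$, uniformly in $z$ and $L$.

We have $\mathcal H^{n-7}(Z)=0$. So for each $j\ge1$ we can cover $Z$ by finitely many small balls $B(z_{ji},r_{ji})$, with $z_{ji}\in Z$ and $r_{ji}<2^{-j}$, such that the numbers $c_{ji}=2^{j+n-4}r_{ji}^{n-7}$ have arbitrarily small total sum $\epsilon\le 1$. Put
$$G=1+\sum_{j,i}c_{ji}G_{z_{ji}},\qquad Y=(G-1)^q/G.$$
Then $G$ is smooth off $Z$, and
$$G\ge2^jr_{ji}^{-3}\quad\text{on }B(z_{ji},2r_{ji}).\tag{3.2}$$
In particular $G$ and $Y$ tend to $\infty$ at $Z$. Jensen's inequality gives $\Delta_\psi G\le C'\epsilon1_O-(G-1)^q$.

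For any smooth $w>0$, integration by parts gives
$$\int|d\varphi-\tfrac12\varphi\, d\psi|^2\ge\int(-\Delta_\psi w/w)\varphi^2.$$
Take $w=\sqrt G$, and take $\epsilon$ so small that $C'\epsilon\le V/4$ on $O$. Then (3.1) gives
$$g^L\succeq V_L:=\tfrac14V+\tfrac12|d\log G|_{g^L}^2+Y\quad\text{on }M\setminus Z.\tag{3.3}$$
In the charts (N2), test (3.3) on products $\varphi(y)\varphi_0(t/T)$. Let $L\to\infty$ and then $T\to\infty$. This gives
$$\bar g\succeq\bar V:=\tfrac14V+\tfrac12|d\log G|_{\bar g}^2+Y\quad\text{on }\Sigma.\tag{3.4}$$

If $n=2$, then $\Sigma$ is a closed $1$-manifold, and $\varphi=1$ in (3.4) shows that it is empty. Whenever $\Sigma\cup Z=\emptyset$, the set $\{|t_L|\le5T\}$ is empty for large $L$. In that case we keep the path of Step 1, put $\rho'=\rho$, and go to Step 7. This starts the induction. Assume now that $n\ge3$.

**Step 4: stretching $\Sigma$ around $Z$.** Since $\mathcal H^{k-1}(Z)=0$, there is $y_0\in\mathbb R^{k-1}\setminus\hat f(Z)$ with $|y_0|<1/100$. Choose $\delta\in(0,1)$ with $|\hat f-y_0|>\delta/2$ on $Z$. Let $r=d_g(\cdot,Z)$, and choose $r_0>0$ such that
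$$Y\ge K(\delta\rho)^{-2}\quad\text{on }\{0<r\le2r_0\}.\tag{3.5}$$

*Claim.* There is a compactly supported path of metrics on $\Sigma$, starting at $\bar g$, all of which are $\ge\bar g$ and $\succeq\bar V/4$. It comes with a smooth $\chi:\Sigma\to[0,1]$, equal to $1$ near $Z$ and to $0$ on $\{r\ge2r_0\}$, whose gradient in the final metric is as small as we wish.

If $Z=\emptyset$, take $\chi=0$ and the constant path. Otherwise make the following choices in order.

- Choose $r_1<r_0/2$ with $Y\ge2(160/r_0)^2$ on $\{0<r\le r_1\}$.
- Choose $c>0$ with $cG^{1/3}<0.8/r_0$ on $\{r\ge r_1\}$.
- Fix $j$ with $c\,2^{j/3}\ge20$ and $2^{1-j}<r_1$.

On $\Sigma$ define
$$h_+=\frac8{r_0-r},\qquad h_-=\max\Big\{cG^{1/3},\ \max_i\Big(\frac{20}{r_{z_{ji}}-r_{ji}}-\frac{20}{r_{ji}}\Big)\Big\}.$$
We set $h_+=\infty$ on $\{r\ge r_0\}$, and $h_-=\infty$ on the closed balls $\bar B(z_{ji},r_{ji})$.

Where the $i$-th term attains the maximum, we have $r_{z_{ji}}<2r_{ji}$. There (3.2) gives $h_-\ge20/r_{ji}$, so
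$$|dh_-|\le(h_-+20/r_{ji})^2/20\le h_-^2/5.$$
Where $cG^{1/3}$ attains the maximum, $|dh_-|=\frac13h_-|d\log G|$. Hence, almost everywhere on the set where the functions are finite,
$$2|dh_-|\le\tfrac12h_-^2+\tfrac29|d\log G|^2,\qquad2|dh_+|\le\tfrac14h_+^2.$$

Put $h_*=h_+-h_-$. If $h_-/h_+\notin[\frac1{10},10]$, then $h_*^2\ge\frac34\max(h_+,h_-)^2$. Otherwise $h_-\ge0.8/r_0$. This forces $r<r_1$, and then $\max(h_+,h_-)\le160/r_0$. In both cases
$$2|dh_*|-h_*^2\le\tfrac29|d\log G|^2+\tfrac12Y\le\tfrac12\bar V-\tfrac18V.$$

Apply Lemma 2.2 on $\Sigma$ with $\alpha=0$, a profile $W_{L'}$, and a measure with $S\ge\frac34\bar V$. Take $A_0=\{r\ge2r_0\}$ and $U_0=\{r>r_0\}$. Take $U_1=\bigcup_iB(z_{ji},r_{ji})$ and $A_1=\{r\le r_2\}$ with $r_2$ small. All these sets are intersected with $\Sigma$.

To obtain $h$, truncate $h_*$ at $\pm(B+2)$, mollify, and add a small positive multiple of $v$. Truncation preserves the last displayed inequality, and the other two changes cause an arbitrarily small error. So the total loss is at most $\bar V/2$. The resulting function $\chi$ has gradient at most $1/L'$ in the final metric. This proves the claim.

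**Step 5: the inductive hypothesis.** On $\Sigma$ put
$$\rho_1=(1-(1-\delta)\chi)\rho,\qquad F=10\,(\rho/\rho_1)(\hat f-y_0).$$
For large $L'$, the final metric of Step 4 has $|d\rho_1|\le2$ and $|dF|\le11/\rho_1$. By (3.5), $\bar V/4\ge K/(16\rho_1^2)$. Near $Z$ we have $|F|>5$, so $\{|F|\le4\}$ is compact in $\Sigma$.

Apply the theorem for $(n-1,k-1)$ to this metric and to $\bar V/4$, $\rho_1/11$ and $F$. Concatenate the resulting path with that of Step 4. Let $F'$ be the new map, let $\rho_2$ be $11$ times the new scale function, and put $e=F'/|F'|$.

We obtain a compactly supported smooth path $\bar g_\tau$ starting at $\bar g$, with
$$\bar g_\tau\ge\bar g/C,\qquad\bar g_\tau\succeq\bar V/C,\qquad\bar g_1\succeq K/(C\rho_2^2),\tag{3.6}$$
$$|d\rho_2|_{\bar g_1}\le C,\qquad|de|_{\bar g_1}\le C/\rho_2.\tag{3.7}$$
Near $Z$ we have $\rho_2=\delta\rho$. Near $Z$, and wherever $|\hat f|\ge\frac12$, we have $e=(\hat f-y_0)/|\hat f-y_0|$.

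Extend $\rho_2$ and $e$ smoothly to a neighbourhood of $\Sigma\cup Z$ in $M$, using the same formulas near $Z$. We can arrange that $0<\rho_2\le\rho$, that $|e|=1$, and that
$$\langle e,\hat f/|\hat f|\rangle\ge\tfrac12\quad\text{wherever }|\hat f|\ge\tfrac12.\tag{3.8}$$
On a small neighbourhood $U_Z$ of $Z$ in $M$,
$$|d\rho_2|_g\le1,\qquad|de|_g\le2/\rho_2,\qquad Y\ge K\rho_2^{-2}.\tag{3.9}$$

**Step 6: inserting the path into the neck.** Choose a smooth $\zeta:M\to[0,1]$ with these properties:

- $\zeta=0$ near $Z$, and $\operatorname{supp}(1-\zeta)\subset U_Z$;
- $\zeta=1$ near the support of the path $\bar g_\tau-\bar g$;
- $|d\zeta|\le\epsilon_0|d\log G|$ in every metric, where $\epsilon_0=\epsilon_0(n,k)$ is small.

A slowly varying function of $\log G$ has these properties. Choose $\Sigma'\Subset\Sigma$ containing $\Sigma\cap\operatorname{supp}\zeta$. We now take $T$ large, and then $L$ large.

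For $i=1,\dots,4$ let $\xi_i(t)\in[0,1]$ be a fixed smooth function of $t/T$. It equals $1$ for $|t|\le iT$ and $0$ for $|t|\ge(i+\frac12)T$. On $M$ we evaluate it at $t=t_L$. Define
$$g'_\tau=g^L+(\Phi_L)_*\big(\bar g_{\tau\xi_3(t)}-\bar g\big),\qquad\rho'=(1-\xi_2)\rho+\xi_2\rho_2.$$
By (N1), $\rho'$ is well defined.

By (N2), $\Phi_L^*g'_\tau$ converges smoothly to the model metric $\bar g_{\tau\xi_3(t)}+dt^2$, uniformly in $\tau$. In particular $g'_\tau\ge g^L/C\ge g/C$.

The scalar curvature of the model differs from that of its slices by $O(T^{-2})$. Integrate (3.6) over the slices, and use that $\bar V$ has a positive lower bound. The resulting inequalities survive a $C^2$-small change of metric, after halving the potentials. So on the image of $\Phi_L$,
$$g'_\tau\succeq V_L/C,\qquad g'_1\succeq\big(V_L+1_{\{|t_L|\le3T\}}K\rho_2^{-2}\big)/C.$$

Glue these inequalities to (3.3) using (2.2), with $\vartheta=\zeta\xi_4$. By (N3), $\vartheta$ is supported in the image of $\Phi_L$. Also $g'_\tau=g^L$ on $\{\vartheta<1\}$. For small $\epsilon_0$ and large $T$, the error term satisfies
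$$\pi^2|d\vartheta|^2\le2\pi^2\epsilon_0^2|d\log G|^2+O(T^{-2})1_O\le V_L/(2C).$$
Thus, on $M\setminus Z$ and with a new $C$,
$$g'_\tau\succeq V_L/C,\qquad g'_1\succeq\big(V_L+1_{\{\zeta=1,\ |t_L|\le3T\}}K\rho_2^{-2}\big)/C.$$

Where $\zeta<1$, (3.9) gives $V_L\ge K\rho_2^{-2}$. Everywhere, $V_L\ge V/4\ge K/(4\rho^2)$. Moreover $\rho'\ge\rho_2$ on $\{|t_L|\le3T\}$, and $\rho'=\rho$ elsewhere. Therefore
$$g'_\tau\succeq V/C,\qquad g'_1\succeq K/(C\rho'^2).$$
These inequalities extend across $Z$, since $\mathcal H^{n-2}(Z)=0$ implies that $Z$ has zero capacity.

On $\{|t_L|\le3T\}$ we have $|d\rho_2|_{g_1'}\le C$ and $|de|_{g_1'}\le C/\rho_2$. In the image of $\Phi_L$ this follows from (3.7) and (N2). The remaining points lie in $U_Z$ by (N3), and there it follows from (3.9). For large $T$ we also have $|d\xi_i|_{g'_1}\le1/\rho$. Hence $|d\rho'|_{g'_1}\le C$.

The required path $g_\tau$ is the path of Step 1 followed by $g'_\tau$, smoothly reparametrized.

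**Step 7: the new map.** Let $w\in[-1,1]$ be a fixed smooth function of $t_L/T$, equal to $\pm1$ for $\pm t_L\ge T$. Put
$$\tilde f=\big(w,\ (1-\xi_1)\hat f+\xi_1e\big),\qquad f'=\xi\tilde f+(1-\xi)f.$$
Here $\xi$ is a fixed cutoff function of $|f|$, equal to $1$ for $|f|\le1$ and to $0$ for $|f|\ge2$. If $\Sigma\cup Z=\emptyset$, read $\xi_1=0$.

The estimates above give $|df'|_{g_1}\le C/\rho'$. Clearly $|f'|\le3$ on $\{|f|\le2\}$. It remains to prove the lower bound.

If $|f|\le1$, then $f'=\tilde f$. Either $|w|=1$ or $\xi_1=1$, so $|f'|\ge1$.

If $1\le|f|\le2$, then $|f_1|\ge\frac12$ or $|\hat f|\ge\frac12$. In the first case $v_L=p\in\{0,1\}$. So $w=\operatorname{sign}f_1$ for large $L$, and $|f'_1|\ge\frac12$. In the second case (3.8) gives $\langle\hat f',\hat f/|\hat f|\rangle\ge\frac12$. ∎

## 4. Equivariant maps to the $(n-2)$-skeleton

Let $M$ and $u$ be as in Theorem B. Replacing $\Gamma$ by the image of $\pi_1M$, we may assume that the associated $\Gamma$-cover $\widetilde M$ is connected. Lift the psc metric, and let $2\sigma_0>0$ be a lower bound for its scalar curvature. Distances, balls and the measure $\mu$ refer to this metric.

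Fix $x_0\in\widetilde M$ and a large number $R>\operatorname{diam}M$. The balls $B(\gamma x_0,R)$ cover $\widetilde M$. Since volume grows at most exponentially, the closed balls $\bar B(\gamma x_0,2R)$ have multiplicity at most $N$, where $N\ge3$ and $\log N=O(R)$.

### 4.1. Colourings

Let $\mathcal S=\{\sigma\in\Gamma\setminus\{1\}:d(x_0,\sigma x_0)\le6R\}$. Fix $m_\infty\in\{2,3\}$. Let $m_\sigma$ be the order of $\sigma$ if it is finite, and $m_\infty$ otherwise. Put $m=\prod_{\sigma\in\mathcal S}m_\sigma$ and
$$\Omega=\big\{(\omega_\sigma:\Gamma\to\mathbb Z/m_\sigma)_{\sigma\in\mathcal S}\ :\ \omega_\sigma(\gamma\sigma)=\omega_\sigma(\gamma)+1\text{ for all }\gamma\big\}.$$
This compact space is a product $\prod_j\Omega_j$ of finite sets, with one factor of size $m_\sigma$ for each $\sigma$ and each coset $\gamma\langle\sigma\rangle$. The group $\Gamma$ acts by left translation, permuting the factors by bijections.

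The *colour* of $\gamma$ is $c_\omega(\gamma)=(\omega_\sigma(\gamma))_\sigma$. It lies in a fixed finite set. If distinct elements have the same colour, their balls $B(\gamma x_0,3R)$ are disjoint.

A *local family* of metrics, functions or maps on $\widetilde M$ is a $\Gamma$-equivariant family indexed by $\omega\in\Omega$, whose restriction to each compact set is locally constant in $\omega$. On a compact set, such a family takes only finitely many values.

Each modification below takes place on relatively compact sets indexed by a free $\Gamma$-set. We make one choice for each orbit representative and each of the finitely many inputs, and then translate. This preserves locality and equivariance.

**Lemma 4.1.** *For all sufficiently large $R$ the following holds. For every $\ell>0$ there are local families of metrics $g$ and of functions $(p_\gamma)_{\gamma\in\Gamma}$ with values in $[0,1]$, such that*
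$$S(g,\mu)\ge\sigma_0,\qquad|dp_\gamma|_g\le\ell,$$
*with $p_\gamma=1$ on $B(\gamma x_0,R)$ and $p_\gamma=0$ outside $B(\gamma x_0,2R)$.*

*Proof.* For $\ell=2/R$, use the lifted metric and the translates of one function. We show that $\ell$ can be halved at a cost of at most $C_n\ell^2\log N$ in $S$. The total cost of any number of halvings is then $O(R^{-2}\log N)=O(1/R)$, which proves the lemma.

Let $g_*$ be the current metric, with norm $|\cdot|_*$. Put $\eta=1/N$ and $\alpha=1-1/\log N$. Use the profile
$$W^{2j}=1+(2s/\ell)^2+(2s/\ell)^{2j}.$$
It satisfies $s/W\le\ell/2$. For $s\le\ell/2$ it has $a^2\le(\log3)/j$, and we take $j$ so large that this is at most $\eta$. Note also that
$$b\le(a+\eta)\eta^{\alpha-1}\le3(a+\eta).$$

Treat the colours in turn. For every $\gamma$ of the current colour, apply Lemma 2.2 on $B(\gamma x_0,3R)$ to the metric obtained so far. Use
$$A_i=\{p_\gamma=i\},\qquad U_0=\{p_\gamma<\tfrac15\},\qquad U_1=\{p_\gamma>\tfrac45\},\qquad h=J(v+2-5p_\gamma),$$
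with $A=20\ell\log N$ in (2.4). Replace $p_\gamma$ by the resulting $v$. Its gradient is at most $\ell/2$, and this persists because the metrics only increase.

We estimate the loss. We have $|\nu|_*\le1$ and $|\nu p_\gamma|\le\ell|\nu|_*$, so
$$-2bX(h)\le4(A+J^2/A)\,ba\,(5\ell|\nu|_*-s)_+.$$
Since $a\le b$ and $1-\alpha^2\ge1/\log N$, the term containing $J^2$ is at most $(1-\alpha^2)b^2J^2$. So $\mathcal L=0$ unless $s<5\ell|\nu|_*$, and in that case
$$\mathcal L\le20A\ell\,ba|\nu|_*\le20A\ell\,(3a^2|\nu|_*+3\eta).$$
If $s\le\ell/2$, then $a^2\le\eta$. Otherwise $|\nu|_*>\frac1{10}$, so $a^2|\nu|_*\le10|X|_*^2$. For small $\varepsilon$ we conclude that
$$\mathcal L+\varepsilon\le400\,\ell^2\log N\,(30|X|_*^2+7\eta).$$

At any point, at most $N$ modifications occur. The final inverse metric is $g_*^{-1}-\sum_\gamma X_\gamma\otimes X_\gamma$, and it is positive. Taking the $g_*$-trace gives $\sum_\gamma|X_\gamma|_*^2\le n$. So the total loss is at most $400(30n+7)\ell^2\log N$. ∎

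### 4.2. Descending through the skeleta

Fix such an $R$. Let $P$ be the simplicial complex whose vertices are the pairs $(\gamma,c)$ with $c$ a colour. A set of vertices spans a simplex if the colours are distinct and the points $\gamma x_0$ are pairwise within $4R$. The group $\Gamma$ acts freely on the simplices, with finitely many orbits.

The functions of Lemma 4.1 define an equivariant map
$$f:\widetilde M\times\Omega\to P,\qquad f_\omega(x)=\frac{\sum_\gamma p_{\gamma,\omega}(x)\,(\gamma,c_\omega(\gamma))}{\sum_\gamma p_{\gamma,\omega}(x)}.\tag{4.1}$$
Let $f^0$ be this map for the initial functions. All the maps (4.1) are linearly homotopic to $f^0$. For maps into $P$, the symbol $|df|$ means the local Lipschitz constant in the variable $x$.

**Proposition 4.2.** *For every $K>0$ there are local families of metrics $g$, smooth functions $\rho>0$, and Lipschitz maps $f$ into $P^{(n-2)}$, such that*
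$$g\succeq K\rho^{-2},\qquad|d\rho|\le1,\qquad|df|\le1/\rho,$$
*and $f$ is equivariantly homotopic to $f^0$ in $P$.*

*Proof.* We prove the statement with $P^{(k)}$ in place of $P^{(n-2)}$, by downward induction on $k$. Constants depend on $P$ but not on $K$.

For $k\ge\dim P$, the map (4.1) has $|df|\le C\ell$. Take $\rho=1/(C\ell)$, with $\ell$ small.

Suppose the statement holds for some $k\ge n-1$. Equivariantly identify a round ball in the interior of each $k$-simplex with $\{|y|\le7\}\subset\mathbb R^k$. By mollification we may assume that $f$ is smooth over $\{|y|<6\}$. This and the change of coordinates alter $\rho$ and $K$ only by constant factors.

The map $f:\widetilde M\times\Omega\to P$ is proper, because it is equivariant between proper cocompact $\Gamma$-spaces. So for large $K$, Theorem 3.1 applies on the preimage of each ball $\{|y|<6\}$, with $V=K\rho^{-2}$. These preimages are disjoint and relatively compact.

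Glue by (2.2), taking for $\vartheta$ a function of $|y\circ f|$ that equals $1$ below $4$ and $0$ above $5$. The error is at most $C\rho^{-2}$, which is absorbed for large $K$. We obtain $g_1,\rho',f'$ satisfying conclusion 3 of Theorem 3.1 on all of $\widetilde M$.

The map $f'$ is linearly homotopic to $f$ and misses every ball $\{|y|<\frac12\}$. Compose it with the radial retraction onto $P^{(k-1)}$, which is Lipschitz off those balls. After dividing $\rho'$ by a constant, we have the statement for $k-1$ with $K/C$ in place of $K$. Since $K$ is arbitrary, this completes the induction. ∎

## 5. Proof of Theorem B

We show that the classes in question are killed by a power of $m$. This suffices. Indeed, $m$ is a power of $m_\infty$ times a unit of $\Lambda$, and we may take both $m_\infty=2$ and $m_\infty=3$.

Put $M_\Omega=(\widetilde M\times\Omega)/\Gamma$, with projection $\pi:M_\Omega\to M$. This is a compact metrizable space of covering dimension $n$.

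Choose a CW model of $E\Gamma$ containing $P$ as a subcomplex. Make $u$ cellular, with lift $\tilde u:\widetilde M\to E\Gamma$. Any two equivariant maps $\widetilde M\times\Omega\to E\Gamma$ are equivariantly homotopic. So $f^0$ is homotopic to $(x,\omega)\mapsto\tilde u(x)$.

### 5.1. Cohomology

Let $c\in H^j(B\Gamma;A)$ with $j\ge n-1$. By Proposition 4.2, $u\pi$ factors up to homotopy through an $(n-2)$-complex. So $\pi^*u^*c=0$ in the sheaf cohomology of $M_\Omega$.

The fibres of $\pi$ are profinite, so the Leray spectral sequence gives
$$H^j(M_\Omega;A)=H^j(M;C(\Omega,A)),$$
where $C(\Omega,A)$ is the module of locally constant functions. Averaging over the finite factors of $\Omega$ is an equivariant map $C(\Omega,A)\to A[1/m]$. On constants it is the localization map. Hence $u^*c$ vanishes in $H^j(M;A[1/m])=H^j(M;A)[1/m]$. This proves part 2.

### 5.2. Reduction to a periodic statement

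Now let $M$ be spin. The homotopy from $f^0$ to $\tilde u$ lies over a finite subcomplex $X_1\subset B\Gamma$ containing $P/\Gamma$. Put $X=X_1^{(n+1)}$. This complex does not depend on $K$.

Each map $f$ of Proposition 4.2 is equivariantly homotopic to $\tilde u$ over $X_1$. The homotopy can be moved to lie over $X$, with its ends fixed. To see this, note that $M_\Omega\times[0,1]$ has dimension $n+1$. So maps from its closed subsets to spheres of dimension at least $n+1$ extend [HW, Chapter VI]. This lets us push the homotopy off each cell of dimension greater than $n+1$.

The cofibre of $ko\to KO$ has homotopy only in negative degrees. Since $\dim X\le n+1$, its $(n+1)$-st homology group on $X$ vanishes. Thus
$$ko_n(X)\to KO_n(X)\quad\text{is injective.}$$

Choose a closed spin manifold $\mathcal N$, of dimension divisible by $8$, with maps $X\xrightarrow{i}\mathcal N\to X$ whose composite is homotopic to the identity. For example, embed a polyhedron homotopy equivalent to $X$ in Euclidean space, and double a smooth regular neighbourhood. We may take $i$ Lipschitz on $P^{(n-2)}/\Gamma$.

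It now suffices to show that $(iu)_*[M]\in KO_n(\mathcal N)$ is killed by a power of $m$. Let $z\in KO^{-n}(\mathcal N)$ be its Poincaré dual. Let $\widetilde{\mathcal N}$ be the $\Gamma$-cover pulled back from $X$, and put $\mathcal N_\Omega=(\widetilde{\mathcal N}\times\Omega)/\Gamma$. The next two lemmas finish the proof.

**Lemma 5.1.** *The pullback of $z$ to $\mathcal N_\Omega$ is zero.*

*Proof.* Represent the $KO$-Thom class of the diagonal in $\mathcal N\times\mathcal N$ as $[\Pi]-[\Pi_0]$. Here $\Pi$ is a smooth function with values in real projection matrices, equal to a constant $\Pi_0$ outside a thin tube about the diagonal. Up to sign, $z$ is the integral of $(iu\times\mathrm{id})^*([\Pi]-[\Pi_0])$ along the fibres of $M\times\mathcal N\to\mathcal N$.

Lift the tube to a neighbourhood of the diagonal of $\widetilde{\mathcal N}\times\widetilde{\mathcal N}$, and extend by $\Pi_0$. This gives a $\Gamma$-invariant Lipschitz projection $\widetilde\Pi$. Consider the bundle
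$$\mathcal M=(\widetilde M\times\widetilde{\mathcal N}\times\Omega)/\Gamma\longrightarrow\mathcal N_\Omega,$$
whose fibre is the spin manifold $\widetilde M$. An equivariant map $F:\widetilde M\times\Omega\to\widetilde{\mathcal N}$ defines the projection
$$\Pi_F(x,y,\omega)=\widetilde\Pi(F(x,\omega),y),$$
which equals $\Pi_0$ off a compact subset of $\mathcal M$.

Let $I(F)\in KO^{-n}(\mathcal N_\Omega)$ be the fibre integral of $[\Pi_F]-[\Pi_0]$. It depends only on the equivariant homotopy class of $F$. For $F=\tilde\imath\tilde u$, excision and base change identify it with the pullback of $\pm z$. So it suffices to show that $I(F)=0$ for $F=\tilde\imath f$, with $f$ from Proposition 4.2 and $K$ large.

Since $M_\Omega$ is compact, the metrics $g_\omega$ are complete, and $\rho$ is bounded above and away from zero. Let $D$ be the fibrewise $Cl_n$-linear Dirac operator of these metrics. The Lichnerowicz formula and Kato's inequality give
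$$\|D\phi\|^2\ge\tfrac14Q_g(|\phi|)\ge\tfrac K4\|\rho^{-1}\phi\|^2.$$
So $D$ is invertible and $\|\rho^{-1}D^{-1}\|\le2/\sqrt K$.

The operator $\mathcal D=\rho^{1/2}D\rho^{1/2}$ is the Dirac operator of $\rho^{-2}g$, under the standard unitary identification. Its inverse is self-adjoint and similar to $\rho^{-1}D^{-1}$. Hence $\|\mathcal D^{-1}\|\le2/\sqrt K$.

Because $\rho|df|\le1$, we have $\|[\mathcal D,\Pi_F]\|\le C$ with $C$ independent of $K$. Let $\mathcal F=\mathcal D|\mathcal D|^{-1}$. The resolvent formula
$$[\mathcal F,\Pi_F]=-\frac1\pi\int_{\mathbb R}(\mathcal D+i\lambda)^{-1}[\mathcal D,\Pi_F](\mathcal D+i\lambda)^{-1}\,d\lambda$$
gives $\|[\mathcal F,\Pi_F]\|\le2C/\sqrt K$.

By the family index theorem [AS], fibre integration is the pairing with the Kasparov class of $\mathcal F$. Since $\mathcal F^2=1$, this cycle extends to the unitization of $C_0(\mathcal M)$. Therefore
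$$I(F)=\operatorname{ind}(\Pi_F\mathcal F\Pi_F)-\operatorname{ind}(\Pi_0\mathcal F\Pi_0).$$
The second family is invertible, since $\Pi_0$ is constant. So is the first once $2C/\sqrt K<1$, because
$$(\Pi_F\mathcal F\Pi_F)^2\ge\big(1-\|[\mathcal F,\Pi_F]\|^2\big)\Pi_F.$$
Thus $I(F)=0$. ∎

**Lemma 5.2.** *The map $KO^*(\mathcal N)[1/m]\to KO^*(\mathcal N_\Omega)[1/m]$ is injective.*

*Proof.* Consider the real C\*-algebra $\mathcal U=\bigotimes_j\operatorname{End}(\mathbb R^{\Omega_j})$. The group $\Gamma$ acts on it, and the diagonal matrices give an equivariant unital embedding $C(\Omega)\subset\mathcal U$. So the unit map from $C(\mathcal N)$ to the section algebra of the bundle $\widetilde{\mathcal N}\times_\Gamma\mathcal U$ factors through $C(\mathcal N_\Omega)$.

Over a closed set $E$ on which the cover is trivial, the unit map is $C(E)\to C(E)\otimes\mathcal U$. This is an isomorphism on $KO_*[1/m]$, because each $|\Omega_j|$ divides $m$. By Mayer–Vietoris for a finite closed cover of $\mathcal N$, the global unit map is also an isomorphism on $KO_*[1/m]$. The lemma follows. ∎

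By Lemmas 5.1 and 5.2, $z$ is killed by a power of $m$. The same then holds for $u_*[M]$ in $KO_n(X)$, in $ko_n(X)$, and in $ko_n(B\Gamma)$. This proves Theorem B. ∎
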